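\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{paran}[thm]{}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\newcommand{\rH}{\mathrm H}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Irr}{Irr}
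\DeclareMathOperator{\ad}{ad}

\title{A proof of Martino's special parameter conjecture\\ about Calogero--Moser families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Martino conjectured that the Calogero--Moser families of a complex reflection group are unions of the Rouquier families of its Hecke algebra. We prove this for all groups and all parameters. For finite Coxeter groups we also prove the converse inclusion. This settles the Gordon--Martino conjecture and determines the Calogero--Moser families of $H_4$, $E_6$, $E_7$ and $E_8$. At equal parameters we show moreover that the spectrum of the Gaudin operators recovers the Kazhdan--Lusztig cells and their characters, as conjectured by Bonnaf\'e--Rouquier. The proofs use the Stokes data of a Knizhnik--Zamolodchikov system with an irregular singularity and involve no case-by-case computation.
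\end{abstract}

\tableofcontents

\section{Introduction}

The irreducible characters of a complex reflection group $W$ carry two partitions of very different origin. The \emph{Calogero--Moser families} come from the blocks of the restricted rational Cherednik algebra \cite{EG,Gor}. The \emph{Rouquier families} come from the blocks of a cyclotomic Hecke algebra \cite{Chl}, and they generalize Lusztig's families. Gordon--Martino \cite{GM} conjectured that for a Coxeter group the Calogero--Moser families are the Lusztig families. Martino \cite{Mar} conjectured that for any $W$ they are unions of Rouquier families (the \emph{special parameter conjecture}), with equality for generic parameters. Bonnaf\'e--Rouquier \cite{BR} refined the Gordon--Martino conjecture to a conjecture about cells.

So far the conjectures on families have been tested by computing both partitions. The series $G(m,p,n)$ was treated in \cite{GM,Mar,Bel,Mar2}. Thiel \cite{Thi} proved the special parameter conjecture at generic parameters for nine exceptional groups, and found that generic equality fails for $G_{25}$. Bonnaf\'e--Thiel \cite{BT} verified it at all parameters for the exceptional groups other than
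\[
G_{16},\dots,G_{19},\quad G_{21},\quad G_{29},\dots,G_{37}.
\]
To our knowledge these fourteen groups, which include $H_4$, $E_6$, $E_7$ and $E_8$, have remained open. The conjecture on cells is known for the symmetric groups \cite{BGW} and in some cases of rank two, see \cite{BR}.

In this article we prove the special parameter conjecture in full (Theorem \ref{thmA}). By Thiel's example, ``unions of'' cannot be improved to ``equal to''. For Coxeter groups we identify the Calogero--Moser families exactly (Theorem \ref{thmB}) and, at equal parameters, also the cells (Theorem \ref{thmC}).

The link between the two algebras is a differential equation depending on a parameter $s$. Its monodromy is the Hecke algebra at $q=e^{2\pi is}$, and its limit $s\to\infty$ is governed by the Cherednik algebra at $t=1/s=0$. In \S2 we show that Calogero--Moser families are detected by the growth in $s$ of the central idempotents of the Hecke algebra. We also show that the solutions with pure exponential asymptotics form an \emph{integral} basis of the Hecke algebra. In \S3 these two facts are played against each other.

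The analytic tools are classical: Levinson's integral equations, Birkhoff factorization as in the Malgrange--Sibuya theorem \cite{Sib}, mutation of Stokes matrices \cite{Dub}, and adiabatic estimates in the manner of Kato. The Stokes phenomenon of dynamical Knizhnik--Zamolodchikov equations has been related to braid groups and quantum groups by Toledano Laredo and Xu \cite{TX,Xu}. The use of Gaudin operators, and the comparison of families with blocks at $t\neq0$, are due to Bonnaf\'e--Rouquier \cite{BR}.

\section{Theoretical basics}

\subsection{Rational Cherednik algebras}

\begin{paran}
We follow the conventions of \cite{BT}. Let $W\subset\mathrm{GL}(V)$ be a finite complex reflection group, and let $(\cdot,\cdot)$ be an invariant Hermitian product, linear in the first variable. For a reflection hyperplane $H$, let $W_H$ be its pointwise stabilizer and $e_H=|W_H|$. Choose $\alpha_H\in V^*$ with kernel $H$ and $\alpha_H^\vee\in V$ spanning $H^\perp$. Let $V^\reg$ be the complement of the hyperplanes.

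A \emph{parameter} is a $W$-invariant family $k=(k_{H,j})$ of complex numbers with $j\in\Z/e_H$. Adding a constant to all $k_{H,j}$ for $H$ in one orbit changes none of the partitions below, so we assume $\sum_jk_{H,j}=0$. Put
\[
\varepsilon_{H,j}=\frac1{e_H}\sum_{w\in W_H}\det(w)^jw,\qquad a_H=e_H\sum_jk_{H,j}\varepsilon_{H,j},\qquad A=\sum_Ha_H .
\]
The element $A$ is central in $\C W$, and the coefficient of $1$ in each $a_H$ is zero. Elements of $\C W$ act on $\C W$ by left multiplication. For $\cF\subseteq\Irr W$ let $e_\cF\in\C W$ be the corresponding central idempotent.
\end{paran}

\begin{paran}
The \emph{rational Cherednik algebra} $\bH$ is the quotient of $\C[t]\otimes\mathrm T(V\oplus V^*)\rtimes W$ by the relations $[x,x']=[y,y']=0$ and
\[
[y,x]=t\langle y,x\rangle+\sum_H\frac{\langle y,\alpha_H\rangle\langle\alpha_H^\vee,x\rangle}{\langle\alpha_H^\vee,\alpha_H\rangle}\sum_je_H(k_{H,j}-k_{H,j+1})\varepsilon_{H,j}
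\]
for $x,x'\in V^*$ and $y,y'\in V$. The PBW theorem \cite{EG} says that $\bH=\C[t]\otimes\C[V]\otimes\C W\otimes\C[V^*]$. The Euler element $\eu=\sum x_iy_i+A$ (dual bases) commutes with $W$ and satisfies $[\eu,x]=tx$ and $[\eu,y]=-ty$.

The invariants $\C[V]^W$ and $\C[V^*]^W$ are central in $\rH_0=\bH/t\bH$. Dividing by those of positive degree gives the \emph{restricted algebra} $\overline\rH$. The Verma module $\Delta(\chi)=\C[V]\otimes\chi$ of $\rH_0$ has an indecomposable reduction to $\overline\rH$ with simple head $L(\chi)$, and these are all the simple $\overline\rH$-modules \cite{Gor}. The blocks of $\overline\rH$ thus partition $\Irr W$ into the \emph{Calogero--Moser $k$-families}. The set of $k$ for which a given $\cF$ is a union of such families is Zariski open, since the central characters of the $L(\chi)$ depend polynomially on $k$ \cite{BR}.
\end{paran}

\subsection{Martino's conjecture}

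\begin{paran}\label{hecke}
Let $B_W=\pi_1(V^\reg/W)$ and $\zeta_H=e^{2\pi i/e_H}$. Let $\sigma_H\in B_W$ be a generator of the monodromy around $H$, lifting the reflection of determinant $\zeta_H$. Let $K$ be the character field of $W$, $\cO$ its ring of integers and $\mu(K)$ its group of roots of unity. Write the group ring of $\C$ as $\cO[q^\C]$. The \emph{cyclotomic Hecke algebra} $\cH$ with parameter $k^\sharp=(k_{H,-j})$ is the quotient of $\cO[q^\C]B_W$ by the relations
\[
\prod_j\bigl(\sigma_H-\zeta_H^j\,q^{k_{H,-j}}\bigr)=0 .
\]
It is defined over $\cO[q^L]$, where $L\subset\C$ is the group generated by the $k_{H,j}/|\mu(K)|$. We use the following known facts.
\begin{itemize}
\item[(H1)] $\cH$ is free of rank $|W|$. See \cite[\S2.2]{CCPP} for the history of this theorem.
\item[(H2)] $\cH$ is split semisimple over $K(q^L)$, and $q\mapsto1$ identifies its irreducible characters with $\Irr W$ \cite{Mal}. We write $e_\cF(q)$ for the central idempotent specializing to $e_\cF$.
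\item[(H3)] There are an integer $N>0$ and a product $Q$ of elements $1-q^l$, $0\neq l\in L$, such that $NQ\,e_\cF(q)$ has coefficients in $\cO[q^L]$. This follows from the shape of the Schur elements \cite[Theorem 4.2.5]{Chl}. The symmetrizing form assumed there exists by \cite{CCPP}.
\end{itemize}
The \emph{Rouquier ring} is obtained from $\cO[q^\C]$ by inverting all $1-q^l$ with $l\ne0$. The \emph{Rouquier $k^\sharp$-families} are the minimal non-empty sets $\cF$ such that $e_\cF(q)$ has coefficients in this ring.
\end{paran}

\begin{conjecture}[Special parameter conjecture, \cite{Mar}]\label{conj}
The Calogero--Moser $k$-families are unions of Rouquier $k^\sharp$-families.
\end{conjecture}

For the rest of \S2 we assume that $k$ is \emph{integral}, meaning that $k_{H,j}\in\Z$ and that $\cH$ splits over $K(q)$. We regard $\cH$ as an $\cO[q^{\pm1}]$-algebra. The operator $A$ is then Hermitian. Its eigenvalues are rational algebraic integers, hence integers.

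\subsection{The dynamical KZ system}

\begin{paran}
For $\xi\in V^*$ and $v\in V$ let $U_v$ be the diagonal operator $w\mapsto\langle v,w\xi\rangle w$ on $\C W$. For $s\in\C$ consider the system
\begin{equation}\label{KZ}
d\psi=-\Bigl(dU_v+s\sum_Ha_H\,d\log\alpha_H\Bigr)\psi,\qquad\psi\colon V^\reg\to\C W .
\end{equation}
For $\xi=0$ this is the flat KZ system of \cite{BMR}. It is flat for all $\xi$, because $U_y$ commutes with $a_H$ for $y\in H$. It is invariant under $(g\cdot\psi)(v)=g\psi(g^{-1}v)$ for $g\in W$.

A path from a base point $p$ to $gp$ acts on germs of solutions at $p$: apply $g$ and continue back along the path. The local exponents along $H$ are $-se_Hk_{H,j}$. So, as in \cite{BMR,GGOR}, this action of $B_W$ factors through the specialization $\cH_q$ of $\cH$ at
\[
q=e^{2\pi is}.
\]
Fix $v_0\in V^\reg$, and put $U=U_{v_0}$ and $u_w=\langle v_0,w\xi\rangle$. On the line $v=\rho v_0$ the system reads
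\begin{equation}\label{line}
\rho\,\partial_\rho\psi=-(\rho U+sA)\psi .
\end{equation}
Throughout we write $\rho=rs$ and $t=1/s$, so that \eqref{line} becomes $t\,r\partial_r\psi=-(rU+A)\psi$.
\end{paran}

\begin{paran}\label{Pi}
Take $v_0$ as base point. For $h\in\cH_q$ let $\Pi_h(\rho)$ be the operator by which $h$ acts on the values of solutions at $\rho v_0$. By rescaling, it is also the action of $h$ at $v_0$ for the system with $\rho\xi$ in place of $\xi$. Hence $\Pi_h$ is entire in $\rho$. It satisfies
\begin{equation}\label{flat}
t\,r\partial_r\Pi_h=-[rU+A,\Pi_h].
\end{equation}
The operator $\Pi_h(0)$ commutes with right multiplication by $W$, so it is an element $\iota_s(h)$ of $\C W$. The algebra map $\iota_s$ is the specialization at $s=0$, so it is an isomorphism for small $s$. By continuity and analytic continuation, $\iota_s(e_\cF(q))=e_\cF$ whenever $q$ is not a pole of $e_\cF(q)$.

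Write $\Pi_\cF$ for $\Pi_h$ with $h=e_\cF(q)$. For $s\notin\R$ we obtain $\Pi_\cF=\sum_m\Pi_m(t)r^m$, where
\begin{equation}\label{rec}
\Pi_0=e_\cF,\qquad(mt+\ad A)\,\Pi_m=-[U,\Pi_{m-1}].
\end{equation}
Each $\Pi_m$ is a polynomial of bidegree $(m,m)$ in $(v_0,\xi)$ with coefficients rational in $t$.
\end{paran}

\subsection{Regular sets of characters}

\begin{defn}
We call $\cF\subseteq\Irr W$ \emph{regular} if no $\Pi_m$ has a pole at $t=0$.
\end{defn}

\begin{prop}\label{criterion}
A set $\cF$ is regular if and only if it is a union of Calogero--Moser families.
\end{prop}

\begin{proof}
Identify $\bH$ with $\C[t,v,\xi]\otimes\C W$ by $f(x)\,w\,g(y)\mapsto f(v)g(\xi)w$. Left multiplication by $\C[V]$ and right multiplication by $\C[V^*]$ become multiplication by functions. Left multiplication by $\eu$ becomes $t\,v\partial_v+U_v+A$, where $v\partial_v$ is the Euler vector field.

Let $I$ be the kernel of $\bH\to\overline\rH$. Let $\mathfrak a\subset\C[t,v,\xi]$ be the ideal generated by $t$ and by the invariants of positive degree in $v$ or in $\xi$. The invariants are central modulo $t$, so $I^{2n}\subseteq\mathfrak a^n\otimes\C W\subseteq I^n$. The $I$-adic completion is therefore $\hat\bH=\C[[t,v,\xi]]\otimes\C W$.

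Let $\cF$ be a union of families, and lift the corresponding central idempotent of $\overline\rH$ to an idempotent $b\in\hat\bH$. The space $b\hat\bH(1-b)$ vanishes modulo $I$. It then vanishes modulo $t$, where $I$ is generated by central elements. It then vanishes altogether, because $t$ is central. The same holds for $(1-b)\hat\bH b$, so $b$ is central.

Multiplication by $b$ is thus a matrix over $\C[[t,v,\xi]]$ which commutes with $t\,v\partial_v+U_v+A$. Since $[\eu,b]=0$, it has components only in bidegrees $(m,m)$. The component of bidegree $(0,0)$ is an idempotent commuting with left and right multiplication by $W$, so it is a central idempotent of $\C W$. It equals $e_\cF$, as we see on the tops of the Verma modules. Hence the components solve \eqref{rec} over $\C[[t]]$, and $\cF$ is regular.

Conversely let $\cF$ be regular, and let $\Pi=\sum_m\Pi_m(0)$ act on $\hat\rH_0=\C[[v,\xi]]\otimes\C W$. By uniqueness in \eqref{rec}, $\Pi$ is idempotent and commutes with left and right multiplication by $W$. It also commutes with $\eu=U_v+A$, whose eigenvalues are generically distinct. So $\Pi=\sum_{j<|W|}c_j\,\eu^j$ for unique $c_j$ in the fraction field of $\C[[v,\xi]]$, and by uniqueness the $c_j$ are $W\times W$-invariant. Hence $p\Pi$ is multiplication by a central element for some non-zero invariant $p$. As $\hat\rH_0$ is torsion free, $\Pi$ is a bimodule endomorphism. It is therefore multiplication by a central idempotent with constant term $e_\cF$. The image of this idempotent in $\overline\rH$ is $1$ on $L(\chi)$ for $\chi\in\cF$ and $0$ on the other simple modules.
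\end{proof}

\begin{lemma}\label{growth}
If $\cF$ is regular, there is $r_*>0$ such that for $|r|<r_*$ the operator $\Pi_\cF$ grows at most polynomially as $s\to\infty$ along any non-real ray.
\end{lemma}

\begin{proof}
Let $\Sigma=-\Sigma\subset\Z$ be the spectrum of the Hermitian operator $\ad A$. By \eqref{rec},
\[
\|\Pi_m(t)\|\le c^m\prod_{j=1}^m\operatorname{dist}(jt,\Sigma)^{-1}
\]
for a constant $c$. On the circle $|t|=1/2m$ the product is $(2m)^m/m!\le(2e)^m$. By regularity $\Pi_m$ has no pole inside this circle, so the bound $(2ec)^m$ holds on the whole disc.

Now let $1/2m\le|t|\le1$ and fix $n\in\Sigma$. Order the points $jt$ by their distance from $n$. The first distance is at least $|\Im t|$, and the $(l+1)$-st is at least $l|t|/2\geq l/4m$. Hence
\[
\prod_{j=1}^m\min(1,|jt-n|)^{-1}\le|\Im t|^{-1}\prod_{l=1}^m\frac{4m}l\le|\Im t|^{-1}(4e)^m .
\]
Taking the product over $n\in\Sigma$, we get $\|\Pi_m(t)\|\le c_1^m|\Im t|^{-|\Sigma|}$ for all non-real $t$ with $|t|\le1$, with $c_1$ independent of $m$ and $t$. Take $r_*=1/c_1$.
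\end{proof}

\subsection{An integral lattice of solutions}

From now on $\xi=(\cdot,\eta)$ for some $\eta\in V^\reg$. We call $p\in V$ \emph{admissible} if all segments $[p,w\eta]$, $w\in W$, lie in $V^\reg$. The admissible points form a dense open set.

\begin{lemma}\label{rays}
There is a unique solution $\psi_1$ of \eqref{KZ} near $\R_{>0}\eta$ with $e^{\langle v,\xi\rangle}\psi_1(v)\to1\in W$ as $v\to\infty$ on this ray. It is entire in $s$. For admissible $p$, let $\psi_w^p$ be the continuation of $w\cdot\psi_1$ along the segment from $w\eta$ to $p$, and let $\Psi^p$ be the matrix with columns $\psi_w^p$. Then for fixed $s$ we have $\Psi^p(\rho p)\,e^{\rho U_p}\to1$ as $\rho\to+\infty$.
\end{lemma}

\begin{proof}
Suppose that $[p,w\eta]\subset V^\reg$. On the ray $v=\rho p+\tau w\eta$, $\tau\ge0$, the function $f=e^{\langle v,w\xi\rangle}\psi$ satisfies $f'=Df-sRf$. Here $D=(\eta,\eta)-U_{w\eta}$ is diagonal, with $D_w=0$ and $\Re D_{w'}>0$ for $w'\ne w$. The matrix $R(\tau)$ is $O(1/(\rho+\tau))$ and has zero diagonal. A solution tends to $w$ if and only if
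\[
f(\tau)=w+s\int_\tau^\infty e^{D(\tau-\tau')}R(\tau')f(\tau')\,d\tau' .
\]
In that case $f_{w'}=O(1/(\rho+\tau))$ for $w'\neq w$. For the norm $\sup_\tau\bigl(|f_w|+(\rho+\tau)^{1/2}\sum_{w'\ne w}|f_{w'}|\bigr)$, the integral operator has norm $O(|s|\rho^{-1/2})$. So for large $\rho$ there is exactly one such solution. It is holomorphic in $s$, and $f(0)=w+O(\rho^{-1/2})$. Taking $w=1$ and $p=\eta$ gives $\psi_1$.

For fixed $\rho$ and large $\tau$, transport from $\tau w\eta$ to $\tau w\eta+\rho p$ is $e^{-\rho U_p}+O(1/\tau)$. So the solution just found is $\psi_w^p$.
\end{proof}

The $\cO[q^{\pm1}]$-module $\cH\psi_1$ consists of solutions which are entire in $s$, and it is stable under monodromy. It therefore defines a local system $\cL$ of $\cO[q^{\pm1}]$-modules on $V^\reg$.

\begin{prop}\label{lattice}
The $\cH$-module $\cH\psi_1$ is free of rank one, and $\Psi^p$ is a basis of $\cL$ for every admissible $p$.
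\end{prop}

\begin{proof}
Continued to $\eta$, the $\psi_w^p$ become $b_w\psi_1$ for certain lifts $b_w\in B_W$ of the elements $w$. By \ref{rays} they are linearly independent for every $s$. So the determinant of $(b_w)$ with respect to a basis of $\cH$, which exists by (H1), has no zero in $\C^\times$. It is thus of the form $cq^n$. At $q=1$ the $b_w$ become the basis $W$ of $\cO W$, so $c\in\cO^\times$. Hence $(b_w)$ is a basis of $\cH$.
\end{proof}

\begin{paran}
Assume that the $u_w$ are distinct. For large $|r|$ we can write $U+A/r=M\Lambda M^{-1}$, where $M=1+O(1/r)$ and the diagonal matrix $\Lambda$ are holomorphic at infinity. Since $A$ has zero diagonal, $\Lambda=U+O(r^{-2})$. Let
\[
S(r)=\operatorname{diag}(S_w(r))=rU+O(1/r)
\]
be the primitive of $\Lambda$. Note that $\operatorname{tr}S=r\operatorname{tr}U$.

Suppose that two fundamental matrices $X$ and $XC$ of \eqref{line} are both of the form $(1+o(1))e^{-\rho U}$ along a ray $\R_{>0}\omega$. Then $e^{-\rho U}Ce^{\rho U}\to1$, so
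\begin{equation}\label{tri}
C_{ww}=1,\qquad C_{ww'}=0\ \text{ for }w\ne w'\text{ unless }\Re\bigl(\omega(u_w-u_{w'})\bigr)>0 .
\end{equation}
\end{paran}

\begin{lemma}\label{sector}
Let $|\omega|=1$, and assume that the numbers $\Im(\omega u_w)$ are distinct. There are $\delta,r_1>0$ and, for each $s\neq0$, a fundamental matrix $X_\omega$ of \eqref{line} on the sector $|\arg(\rho/\omega)|\le\pi/2+\delta$ with the following properties.
\begin{itemize}
\item[(a)] For fixed $s$ we have $X_\omega e^{\rho U}\to1$ as $\rho\to\infty$.
\item[(b)] $X_\omega e^{sS(\rho/s)}$ is bounded for $|\rho|\ge r_1|s|$, uniformly in $s$.
\item[(c)] If $\pm i\omega v_0$ are admissible, then $X_\omega$ is a basis of $\cL$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\omega=1$. Substituting $X=M(\rho/s)\,G\,e^{-sS(\rho/s)}$ gives
\[
\partial_\rho G=-[\Lambda,G]-RG,\qquad R=M^{-1}\partial_\rho M=O(|s/\rho^2|).
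\]
For small $\delta$ and $w\ne w'$, choose $\omega_{ww'}=e^{\pm i(\pi/2-2\delta)}$ with $\Re(\omega_{ww'}(u_w-u_{w'}))<0$. Put $\omega_{ww}=1$. Let $m(\rho)=\max_\pm\Re(e^{\pm2i\delta}\rho)$. The domain $m(\rho)>r_0|s|$ is stable under translation in all these directions. On it consider the equation
\[
G_{ww'}(\rho)=\delta_{ww'}+\int_{\rho+\R_{\geq0}\omega_{ww'}}\exp\Bigl(\int_\rho^{\rho'}(\Lambda_w-\Lambda_{w'})\Bigr)(RG)_{ww'}(\rho')\,d\rho' .
\]
For large $r_0$ the exponential has modulus at most $1$, and the integral of $\|R\|$ is $O(|s|/m(\rho))$. So the right-hand side is a contraction on bounded holomorphic functions, and its fixed point is $G=1+O(|s|/m(\rho))$. As $m(\rho)\ge|\rho|\sin\delta$ on the sector, (a) and (b) follow.

By \ref{rays} and \eqref{tri} we have $\Psi^{\pm iv_0}=X_1C_\pm$, where $C_+$ and $C_-$ are unitriangular for opposite orders. By \ref{lattice}, the matrix $C_+^{-1}C_-$ has entries in $\cO[q^{\pm1}]$. The entries of the two unitriangular factors of such a product are polynomials over $\Z$ in the entries of the product. Hence $C_\pm\in\mathrm{GL}(\cO[q^{\pm1}])$, which proves (c).
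\end{proof}

\subsection{Adapted frames}

Lemma \ref{sector} gives integral bases with good asymptotics when $r$ is large. Lemma \ref{growth} applies when $r$ is small. We now bridge the gap.

\begin{paran}
Assume that $S$ continues holomorphically to a simply connected neighbourhood $\Omega\subset\C^\times$ of $\R_{>0}$. Pull $\cL$ back along $(r,s)\mapsto rsv_0$. A \emph{frame} is a pair of bases, $Y_+$ over $\Omega\times(\C\setminus\R_{\le0})$ and $Y_-$ over $\Omega\times(\C\setminus\R_{\ge0})$, both of determinant $e^{-rs\operatorname{tr}U}$. We have
\[
Y_-=Y_+C^\uparrow\ \text{ for }\Im s>0,\qquad Y_-=Y_+C^\downarrow\ \text{ for }\Im s<0,
\]
with $C^\uparrow,C^\downarrow\in\mathrm{SL}(\cO[q^{\pm1}])$. Put $G_\pm=Y_\pm e^{sS(r)}$. These matrices have determinant $1$, so their inverses are bounded wherever they are.

A matrix over $\cO[q^{\pm1}]$ is a combination of \emph{monomials} $q^n\mathbf e_{ww'}$, where $\mathbf e_{ww'}$ is a matrix unit. We have
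\[
e^{-sS}\,q^n\mathbf e_{ww'}\,e^{sS}=e^{-sd}\,\mathbf e_{ww'},\qquad d=S_w(r)-S_{w'}(r)-2\pi in .
\]
We call $d$ the \emph{exponent} of the monomial at $r$. Exponents add under multiplication. For fixed $r$ they form a discrete subset of a vertical strip.
\end{paran}

\begin{defn}
Let $|\theta|<\pi/2$. A frame is \emph{$\theta$-small} at $r$ if
\[
\Im(e^{i\theta}d)<0\ \text{ for all monomials of }C^\uparrow-1,\qquad\Im(e^{i\theta}d)>0\ \text{ for all monomials of }C^\downarrow-1 .
\]
It is \emph{$\theta$-adapted} at $r$ if in addition $G_\pm$ is bounded as $s\to\infty$ in the half-plane $\pm\Re(e^{-i\theta}s)\ge0$.
\end{defn}

\begin{lemma}\label{propagate}
Suppose that a frame is $\theta$-small on a connected open set $D\subseteq\Omega$ and $\theta$-adapted on a non-empty open subset of $D$. Then it is $\theta$-adapted on $D$. Moreover $G_+$ has an asymptotic expansion in powers of $1/s$ in its half-plane, locally uniformly in $r\in D$ and with holomorphic coefficients.
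\end{lemma}

\begin{proof}
We work near an arbitrary point of $D$. On the line $\ell=ie^{i\theta}\R$ we have $G_-=G_+J$, where $J-1$ and its derivatives decay exponentially. Let $\tilde J=1+\beta(J-1)$, where $\beta$ is a smooth cut-off equal to $0$ for $|s|\le R$ and to $1$ for $|s|\ge R+1$. For large $R$, the function $\tilde J-1$ is small in the Sobolev space $H^1(\ell)$.

This space is a Banach algebra. The Cauchy projections $\mathrm{pr}_\pm$ split it into two closed subspaces $H^1_\pm$. Their elements extend holomorphically to the respective half-plane, continuously up to $\ell$, and vanish at infinity. Solve
\[
\Phi_+=1-\mathrm{pr}_+\bigl(\Phi_+(\tilde J-1)\bigr)
\]
by a Neumann series. Then $\Phi_-:=\Phi_+\tilde J=1+\mathrm{pr}_-(\Phi_+(\tilde J-1))$. Both $\Phi_\pm$ are close to $1$ and holomorphic in $r$. Since $s^n\Phi_+(\tilde J-1)\in H^1(\ell)$ for all $n$, expanding the Cauchy kernel gives asymptotic expansions of $\Phi_\pm$ in $1/s$.

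The functions $G_\pm\Phi_\pm^{-1}$ agree on $\ell$ for $|s|>R+1$. They glue to a function $g(r,s)$ which is holomorphic for $|s|>R+1$. The frame is adapted at $r$ exactly when the Laurent coefficients of $g(r,\cdot)$ of positive degree vanish. These coefficients are holomorphic in $r$. So the interior of the set where the frame is adapted is closed in $D$, and hence equals $D$. The expansion follows from $G_+=g\Phi_+$.
\end{proof}

Call $\theta$ \emph{generic} for $r$ if $e^{i\theta}d\notin\R$ for the exponents of all monomials other than the $\mathbf e_{ww}$. Only finitely many exponents lie near the line $e^{-i\theta}\R$. So in this case the signs of all $\Im(e^{i\theta}d)$ are constant on a disc around $r$.

\begin{lemma}\label{mutate}
If some frame is $\theta$-adapted near $r$ and $\theta'$ is generic for $r$, then some frame is $\theta'$-adapted near $r$.
\end{lemma}

\begin{proof}
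Suppose $\theta'>\theta$. The other case is symmetric, with the roles of $Y_+$ and $Y_-$ exchanged. Let $\Gamma_{\epsilon\epsilon'}$ be the open cone where $\Im(e^{i\theta}d)$ has sign $\epsilon$ and $\Im(e^{i\theta'}d)$ has sign $\epsilon'$. Let $\mathcal N_{\epsilon\epsilon'}$ be the span of the monomials whose exponent at $r$ lies in this cone. The cones $\Gamma_{-+}$ and $\Gamma_{+-}$ contain only finitely many exponents, so $\mathcal N_{-+}$ and $\mathcal N_{+-}$ are nilpotent rings.

Write $C^\uparrow=1+a+b$ with $a\in\mathcal N_{-+}$ and $b\in\mathcal N_{--}$. In $(1-a)C^\uparrow=1+b-a^2-ab$, the least value of $|\Im(e^{i\theta}d)|$ on the $\mathcal N_{-+}$-part is larger than it was on $a$. After finitely many such steps this part is zero. Treating $C^\downarrow$ likewise, we obtain
\[
C^\uparrow=N_+C',\qquad C^\downarrow=C''N_-^{-1},
\]
where $N_+\in1+\mathcal N_{-+}$, $C'\in1+\mathcal N_{--}$, $N_-\in1+\mathcal N_{+-}$ and $C''\in1+\mathcal N_{++}$. The frame $(Y_+N_+,Y_-N_-)$ has transition matrices $C'N_-$ and $N_+^{-1}C''$, so it is $\theta'$-small.

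On $\theta'-\pi/2\le\arg s\le\theta+\pi/2$, both $G_+$ and $e^{-sS}N_+e^{sS}$ are bounded. On $\theta+\pi/2\le\arg s\le\theta'+\pi/2$ we have $Y_+N_+=Y_-C'^{-1}$, and both $G_-$ and $e^{-sS}C'e^{sS}$ are bounded. So $Y_+N_+e^{sS}$ is bounded on its new half-plane. The same argument applies to $Y_-N_-$, which equals $Y_+C''$ for $\Im s<0$. Only finitely many strict inequalities were used, so all this remains true near $r$.
\end{proof}

\begin{prop}\label{frames}
Choose $v_0$ such that the $\Im u_w$ are distinct, $\pm iv_0$ are admissible, and $rU+A$ has simple spectrum for all $r>0$. Then there is a $0$-adapted frame at every $r$ in a dense open subset of $\Omega$.
\end{prop}

\begin{proof}
Such a $v_0$ exists: the first two conditions are open and dense, and the third is achieved by a small rotation of $v_0$. The third condition provides $\Omega$.

The differences $S_w-S_{w'}$, $w\ne w'$, are not constant. So the points of $\Omega$ where one of them lies in $2\pi i\Z$ form a closed discrete set, whose complement $\Omega^\circ$ is connected. Every point of $\Omega^\circ$ has a generic $\theta$. Call $r\in\Omega^\circ$ \emph{good} if some frame is $\theta$-adapted near $r$ for some $\theta$. This is an open condition.

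By \ref{sector}, the pair $(X_1,X_{-1})$ defines a frame. Its determinants are correct by \ref{sector}(a) and $\operatorname{tr}A=0$. Its finitely many exponents have the form $r(u_w-u_{w'})+O(1)$. So \eqref{tri} and \ref{sector}(b) show that it is $0$-adapted near any large positive $r$. Thus good points exist.

Let $r\in\Omega^\circ$ be a limit of good points. Choose $\theta'$ generic for $r$, and a disc $D\ni r$ on which the signs of all $\Im(e^{i\theta'}d)$ are constant. By \ref{mutate}, some frame is $\theta'$-adapted near a good point of $D$. It is $\theta'$-small on all of $D$, hence adapted on $D$ by \ref{propagate}. So all points of $\Omega^\circ$ are good. Finally apply \ref{mutate} at the points for which $\theta'=0$ is generic.
\end{proof}

\subsection{An adiabatic lemma}

The last ingredient is needed only for Coxeter groups.

\begin{lemma}\label{adiabatic}
Let $B(r)=B_0+rB_1$ with $B_0,B_1$ Hermitian, and let $\phi^\circ\in\ker B_0$. For $\hbar>0$ let $\phi(r,\hbar)$ be the entire solution of $i\hbar\,r\partial_r\phi=B\phi$ with $\phi(0,\hbar)=\phi^\circ$. Suppose that $\phi\sim\sum_{m\ge0}\hbar^m\phi_m(r)$ as $\hbar\to0$, locally uniformly in $r>0$ and with analytic coefficients. Then the Taylor coefficients of $\phi$ at $r=0$, which are rational in $\hbar$, have no pole at $\hbar=0$.
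\end{lemma}

\begin{proof}
It suffices to show that each $\phi_m$ is analytic at $0$, with $\phi_m(0)=\delta_{m0}\phi^\circ$. For then $\sum\hbar^m\phi_m$ is a solution over $\C[[r,\hbar]]$ with the correct initial value.

By Rellich's theorem \cite[II.6]{Kat}, an analytic unitary change of basis near $r=0$ makes $B=\operatorname{diag}(\beta_j(r))$. It replaces $\partial_r$ by $\nabla=\partial_r+R(r)$ with $R$ analytic and skew-Hermitian. Integrating the equation and comparing powers of $\hbar$ gives $B\phi_m=g$, where $g=ir\nabla\phi_{m-1}$ and $\phi_{-1}=0$. We use induction on $m$. Thus $g$ is analytic at $0$ and $g(0)=0$.

\emph{Step 1: if $\beta_j\not\equiv0$, then $\phi_{m,j}=g_j/\beta_j$ has no pole at $0$.} We may assume $m\geq1$. The difference $f=\phi-\sum_{l<m}\hbar^l\phi_l$ vanishes at $0$ and satisfies $i\hbar r\nabla f=Bf-\hbar^mg$. Let $\Theta$ be a real diagonal primitive of $B/r$, with $\Theta_j(0)=0$ if $\beta_j(0)=0$. Then $\tilde f=e^{i\Theta/\hbar}f$ satisfies
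\[
\tilde f(r)=i\hbar^{m-1}I(r)-\int_0^r\tilde R\tilde f,\qquad I_j(r)=\int_0^re^{i\Theta_j(u)/\hbar}g_j(u)\,\frac{du}u ,
\]
where $\|\tilde R\|=\|R\|$. If $\beta_j\equiv0$, then $g_j=0$. If $g_j/\beta_j$ is analytic, integration by parts gives $I_j=O(\hbar)$.

Otherwise $g_j$ and $\beta_j$ vanish to orders $n$ and $a$ with $1\le n<a$. Change variables so that $\Theta_j=\pm u^a$, and recall that
\[
\int_0^\infty u^{n-1}e^{\pm iu^a}du=\tfrac1a\Gamma(n/a)e^{\pm\pi in/2a}\ne0 .
\]
It follows that $\hbar^{-n/a}I_j(r)$ is bounded uniformly in $\hbar$ and in small $r$. For each $r>0$ it tends to a non-zero limit which is independent of $r$.

Suppose this case occurs, and let $\gamma\in(0,1)$ be the least of the numbers $n/a$. Gronwall's inequality gives $\|\tilde f(r)-i\hbar^{m-1}I(r)\|\le c\,r\,\hbar^{m-1+\gamma}$. For a fixed small $r$ we conclude that $\|f(r)\|\ge c'\hbar^{m-1+\gamma}$ with $c'>0$. This contradicts $f(r)=O(\hbar^m)$.

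\emph{Step 2: the other components.} If $\beta_j\equiv0$, the relation $B\phi_{m+1}=ir\nabla\phi_m$ gives $(\nabla\phi_m)_j=0$. By Step 1 this is a linear system with analytic coefficients for these components. So $\phi_m$ is analytic at $0$.

\emph{Step 3: the initial value.} Now let $f=\phi-\sum_{l\le m}\hbar^l\phi_l$. Then $\nabla f=(i\hbar r)^{-1}Bf-\hbar^m\nabla\phi_m$. As $iB$ and $R$ are skew-Hermitian, $\|f(0)\|\le\|f(r)\|+c\,r\,\hbar^m$. Divide by $\hbar^m$, let $\hbar\to0$ and then let $r\to0$. This gives $\phi_m(0)=\delta_{m0}\phi^\circ$.
\end{proof}

\section{Results}

\begin{thm}\label{thmA}
For every complex reflection group and every parameter $k$, the Calogero--Moser $k$-families are unions of Rouquier $k^\sharp$-families. That is, Conjecture \ref{conj} holds.
\end{thm}

Now let $W$ be a finite Coxeter group, and let $k_{H,0}=-k_{H,1}$ be positive integers. Then $k$ is integral, and $\cH$ is the Iwahori--Hecke algebra with its standard basis $(T_w)$. The \emph{Lusztig families} are the sets of characters attached to the two-sided Kazhdan--Lusztig cells. We refer to \cite{Lus03} for Lusztig's properties P1--P15, which hold in particular at equal parameters.

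\begin{thm}\label{thmB}
For $W$ and $k$ as above the following holds.
\begin{itemize}
\item[(a)] A set $\cF$ is a union of Calogero--Moser families if and only if the matrix of multiplication by $e_\cF(q)$ in the basis $(T_w)$ has no pole at $q=0$ and is diagonal there.
\item[(b)] If P1--P15 hold, the Calogero--Moser families are the Lusztig families.
\end{itemize}
\end{thm}

In particular $H_4$, $E_6$, $E_7$ and $E_8$ have $13$, $17$, $35$ and $46$ Calogero--Moser families for $k\neq0$. Unequal parameters occur only in types $B_n$, $I_2(m)$ and $F_4$, where the equality with Lusztig's families was already known \cite{GM,BeT,BT}. So the Gordon--Martino conjecture holds for all finite Coxeter groups.

For the last theorem, let $v_0$ and $\eta$ be generic points of the fundamental chamber. The \emph{Gaudin operators}
\[
\mathcal D_y(r)=rU_y+\sum_H\frac{\alpha_H(y)}{\alpha_H(v_0)}\,a_H,\qquad y\in V,
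\]
commute, because \eqref{KZ} is flat. They are symmetric for real $y$ and $r$, and $\mathcal D_{v_0}(r)=rU+A$. By Rellich's theorem they have rank one eigenprojections $\mathsf p_w(r)$ which are analytic for $r\ge0$. We label them so that $\mathsf p_w(\infty)$ is the projection onto $\C w$. Let $\lambda_w\in V^*$ be the joint eigenvalue of the $\mathcal D_y(0)$ on the image of $\mathsf p_w(0)$. Bonnaf\'e--Rouquier \cite{BR} describe their one-sided cells as the fibres of $w\mapsto\lambda_w$, and their cellular characters as the characters of the joint eigenspaces.

\begin{thm}\label{thmC}
At equal parameters, $\lambda_w=\lambda_{w'}$ if and only if $w$ and $w'$ lie in the same Kazhdan--Lusztig right cell. The joint eigenspaces of the $\mathcal D_y(0)$ on $\C W$ afford the characters of these cells.
\end{thm}

\subsection{Complex reflection groups}

\begin{prop}\label{key}
Let $k$ be integral and let $\cF$ be regular. Consider a frame which is $0$-adapted at a point $r$ such that $|r|<r_*$ and the $\Re S_w(r)$ are distinct. Order $W$ by decreasing $\Re S_w(r)$. Then $C^\uparrow=C_1C_2$ in $\mathrm{GL}(\cO((q)))$, with $C_1$ upper unitriangular and $C_2$ lower triangular. The matrix of $e_\cF(q)$ in the basis $Y_+$ is $C_1E_0C_1^{-1}$, where $E_0$ is diagonal with entries in $\{0,1\}$.
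\end{prop}

\begin{proof}
Each monomial $q^n\mathbf e_{ww'}$ of $C^\uparrow-1$ satisfies $2\pi n>\Im(S_w-S_{w'})$. Summing around a cycle of indices, the total power of $q$ is positive. Hence all principal minors of $C^\uparrow$ lie in $1+q\cO[q]$. They are units in $\cO((q))$, which gives the factorization.

Let $E^\pm$ be the matrix over $K(q)$ of $e_\cF(q)$ in the basis $Y_\pm$. Then
\[
e^{-sS}E^\pm e^{sS}=G_\pm^{-1}\,\Pi_\cF\,G_\pm .
\]
By \ref{growth} this grows at most polynomially along each ray in the first open quadrant (for the sign $+$) or in the second (for the sign $-$). Along these rays $q\to0$.

Suppose that $E^+_{ww'}\ne0$ has order $n$ at $q=0$, and let $d$ be the exponent of $q^n\mathbf e_{ww'}$. Then $\Re(sd)\ge0$ for $0<\arg s<\pi/2$. Letting $\arg s\to0$ gives $\Re S_w\ge\Re S_{w'}$. So $E^+$ is upper triangular. Letting $\arg s\to\pi$ shows in the same way that $E^-$ is lower triangular. Since $E^-=(C^\uparrow)^{-1}E^+C^\uparrow$, the idempotent
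\[
E_0=C_1^{-1}E^+C_1=C_2E^-C_2^{-1}
\]
is both upper and lower triangular. It is therefore diagonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\cF$ be a union of Calogero--Moser families. First let $k$ be integral. By \ref{criterion} the set $\cF$ is regular. By \ref{frames} there are a point $r$ and a frame as in \ref{key}, since the functions $S_w-S_{w'}$ are not constant. So $e_\cF(q)$ preserves $\cO((q))\otimes\cH\psi_1$. By \ref{lattice} this means that
\begin{equation}\label{int}
e_\cF(q)\in\cO((q))\otimes\cH .
\end{equation}

Now let $k$ be arbitrary. By (H3) we can write $e_\cF(q)=h/NQ$, where $h$ has coefficients in $\cO[q^L]$ with respect to a basis of the generic Hecke algebra. Choose a homomorphism $\nu\colon L\to\Z$ with the following two properties:
\begin{itemize}
\item $\nu$ is injective on the finite set consisting of $0$ and the powers of $q$ occurring in $h$ and in the factors of $Q$;
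\item $\cF$ is a union of Calogero--Moser $\nu(k)$-families.
\end{itemize}
This is possible. Both conditions are Zariski open in $\mathrm{Hom}(L,\C)$ and hold for the inclusion $L\subset\C$, and $\mathrm{Hom}(L,\Z)$ is Zariski dense.

The parameter $\nu(k)$ is integral by (H2), and its idempotent for $\cF$ is $\nu(h)/N\nu(Q)$. By \eqref{int}, all coefficients of $\nu(h)/N$ lie in $\cO$. By the first property, so do those of $h/N$. Hence $e_\cF(q)$ has coefficients in the Rouquier ring.
\end{proof}

\subsection{Families of Coxeter groups}

\begin{paran}\label{coxframe}
Let $v_0$ and $\eta$ lie in the fundamental chamber $\mathcal C$, with the real numbers $u_w$ distinct. By Rellich's theorem $S$ is real and analytic on $\R_{>0}$, so a domain $\Omega$ exists. We construct one frame which is $0$-adapted at all $r>0$.

The points $\pm iv_0$ are admissible, and $X_{\pm i}=\Psi^{\pm iv_0}$ by \ref{rays} and \eqref{tri}. Consider the path which runs from $\eta$ to $v_0$ in $\mathcal C$, along a quarter circle to $iv_0$, and then straight to $w\eta$. After $v_0$, its interior lies in the convex set $\{v:\Im v\in\mathcal C\}$. So it represents the positive lift of $w$ to $B_W$. The complex conjugate path represents $\overline{T_w}=T_{w^{-1}}^{-1}$. On the positive $\rho$-axis we therefore have
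\[
X_i=(T_w\psi_1)_w,\qquad X_{-i}=(\overline{T_w}\psi_1)_w=X_iR .
\]
Here $R$ is the matrix of the bar involution. Thus $R\overline R=1$, where $\overline q=q^{-1}$. By \eqref{tri}, $R$ is unitriangular, with off-diagonal entries only where $u_w>u_{w'}$.

Let $w_0$ be the longest element. Apply the same argument to $-w_0v_0\in\mathcal C$ and translate by $w_0$. This gives $X_i=X_{-i}R'$ on the negative $\rho$-axis, where $R'_{ww'}=R_{w_0w,w_0w'}$. So $R'\overline{R'}=1$, and by \eqref{tri} the off-diagonal entries of $R'$ occur only where $u_w<u_{w'}$.

The usual recursion for the Kazhdan--Lusztig basis \cite[Theorem 5.2]{Lus03} gives matrices $P,P'\equiv1\bmod q$ over $\Z[q]$, unitriangular for the same orders as $R$ and $R'$, with $P=R\overline P$ and $P'=\overline{R'}\,\overline{P'}$. Define a frame by
\[
Y_+=X_iP=X_{-i}\overline P\quad(\Re\rho>0),\qquad Y_-=X_iP'=X_{-i}\overline{P'}\quad(\Re\rho<0).
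\]
Then $C^\uparrow=P^{-1}P'\equiv1\bmod q$ and $C^\downarrow=\overline{C^\uparrow}$. Since $S$ is real on $\R_{>0}$, the frame is $0$-small on a connected neighbourhood of $\R_{>0}$.

Let $r$ be near a large positive number. The exponents of $P-1$ have $\Re d>0$ and $\Im d<0$. So $e^{-sS}Pe^{sS}$ is bounded on the closed first quadrant, and by \ref{sector}(b) so is $G_+$. The matrices $P'$, $\overline{P'}$ and $\overline P$ handle the second, third and fourth quadrant in the same way. By \ref{propagate}, the frame is $0$-adapted at every $r>0$, and $G_+$ has an asymptotic expansion there.
\end{paran}

\begin{proof}[Proof of Theorem \ref{thmB}(a)]
As $P\equiv1\bmod q$, the condition in (a) is equivalent to the same condition for the matrix $E^+$ of $e_\cF(q)$ in the basis $Y_+$.

If $\cF$ is a union of families, apply \ref{criterion} and \ref{key} at a generic small $r>0$. Since $C^\uparrow\equiv1\bmod q$, also $C_1\equiv1\bmod q$. So $E^+=E_0+O(q)$ with $E_0$ diagonal.

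Conversely, suppose that $E^+=E_0+O(q)$ with $E_0$ diagonal. Let $s=i/\hbar$ and $r>0$. Then $e^{sS}$ is unitary and $q=e^{-2\pi/\hbar}$, so
\[
\Pi_\cF=G_+e^{-sS}E^+e^{sS}G_+^{-1}=G_+E_0G_+^{-1}+O(e^{-2\pi/\hbar}).
\]
Hence $\Pi_\cF$ has an asymptotic expansion in powers of $\hbar$. By \eqref{flat}, Lemma \ref{adiabatic} applies with $B(r)=\ad(rU+A)$. So the $\Pi_m$ have no pole at $t=0$ for our choice of $(v_0,\xi)$. Such choices are Zariski dense, so $\cF$ is regular. Now apply \ref{criterion}.
\end{proof}

\begin{paran}\label{leading}
We recall Geck's leading matrix coefficients \cite[\S\S1.4--1.5]{GJ}. The irreducible representations $\varrho_\chi$ of $\cH$ can be realized over $\R(q)$ so that, for suitable integers $a_\chi$, all $q^{a_\chi}\varrho_\chi(T_w)$ are regular at $q=0$. Their values $c_w=(c_w^\chi)_\chi$ at $q=0$ form a basis of $\cJ=\prod_\chi\mathrm{Mat}_{\chi(1)}(\R)$.

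For $j\in\cJ$ let $h_j\in\R(q)\otimes\cH$ be the element with $\varrho_\chi(h_j)=j_\chi$ for all $\chi$. The map $h\mapsto(q^{a_\chi}\varrho_\chi(h))_\chi$ is an isomorphism of left modules. So the matrix of $h_j$ in the basis $(T_w)$ is regular at $q=0$. Its value there is the matrix of left multiplication by $j$ in the basis $(c_w)$.

Under P1--P15, the algebra $\cJ$ is Lusztig's asymptotic algebra, with basis $t_w=\pm c_w$ \cite[\S2.3]{GJ}. By \cite[Chapter 18]{Lus03}, each two-sided cell spans a direct factor of $\cJ$, whose simple modules form its Lusztig family. Moreover $t_wt_{w'^{-1}}\neq0$ if and only if $w$ and $w'$ lie in the same left cell.
\end{paran}

\begin{proof}[Proof of Theorem \ref{thmB}(b)]
Let $1_\cF\in\cJ$ be the central idempotent of $\cF$, so that $h_{1_\cF}=e_\cF(q)$. By (a) and \ref{leading}, $\cF$ is a union of Calogero--Moser families if and only if $1_\cF t_w\in\{0,t_w\}$ for all $w$. This holds for Lusztig families.

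Conversely, if it holds, let $\mathcal W=\{w:1_\cF t_w=t_w\}$. For $w$ and $w'$ in one left cell we have $t_wt_{w'^{-1}}\ne0$, so $w\in\mathcal W$ if and only if $w'^{-1}\in\mathcal W$. Thus $\mathcal W$ is stable under inversion and is a union of left cells. It is therefore a union of two-sided cells, and $\cF$ is a union of Lusztig families.
\end{proof}

\subsection{Cells of Coxeter groups}

\begin{paran}\label{cellfacts}
At equal parameters we use the following facts from \cite{Lus84,Lus03}; see \cite{GJ} for the non-crystallographic types. Each right cell contains one distinguished involution $z$ and spans $t_z\cJ$. The $t_z$ are orthogonal idempotents. The multiplicity of $\chi$ in the character of the cell is the rank of $t_z$ on $\chi$. Each family has a unique character of minimal $b$-invariant, the special one, and it occurs exactly once in each cell belonging to the family.

We also use three facts from \cite{BR}, where $e=|W|^{-1}\sum_w w$ and $Z$ is the centre of $\rH_0$.
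\begin{itemize}
\item[(i)] We have $e\rH_0e=eZ$, and $Z$ acts on the fibre $\chi$ of $\Delta(\chi)$ at $v_0$ by polynomials in the $\mathcal D_y(0)$.
\item[(ii)] Two characters on which the $\mathcal D_y(0)$ have a common joint eigenvalue lie in one Calogero--Moser family.
\item[(iii)] If $\chi$ has minimal $b$-invariant in its Calogero--Moser family, then $eL(\chi)\ne0$.
\end{itemize}
\end{paran}

\begin{proof}[Proof of Theorem \ref{thmC}]
Use the frame of \ref{coxframe}, and let $s\in i\R_{>0}$. Equation \eqref{line} has a fundamental matrix $\Xi(r)=(1+O(r))\,r^{-sA}$, with first factor entire, and $\Xi(r)$ is unitary for $r>0$. Since $A$ is central, \ref{Pi} gives $\Pi_h=\Xi\,\iota_s(h)\,\Xi^{-1}$. The matrix $\Theta_s=\Xi^{-1}Y_+$ does not depend on $r$. It is bounded with bounded inverse as $s\to i\infty$. Let $\Theta$ be a limit of $\Theta_s$ along some sequence.

We claim that the $w$-th column of $\Theta$ spans the image of $\mathsf p_w(0)$. As $\mathsf p_w$ commutes with $rU+A$, we have $\partial_r(\Xi^{-1}\mathsf p_w\Xi)=\Xi^{-1}\mathsf p_w'\Xi$. Hence
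\[
\|\Xi(r)^{-1}\mathsf p_w(r)\,\Xi(r)-\mathsf p_w(0)\|\le cr\qquad(0<r\le1),
\]
uniformly in $s$. On the other hand, the leading term $G_0$ of $G_+$ satisfies $(rU+A)G_0=G_0\,r\Lambda$ by \eqref{line}. So its $w$-th column lies in the image of $\mathsf p_w(r)$. The claim follows by letting $s\to i\infty$ and then $r\to0$.

Regard $\Theta$ as a map $\cJ_\C\to\C W$ which sends $c_w$ to its $w$-th column. The matrix of $h_j$ in the basis $Y_+$ is $\Theta_s^{-1}\iota_s(h_j)\Theta_s$. By \ref{leading}, the elements $\iota_s(h_j)$ converge along our sequence to an element $\iota(j)\in\C W$ with
\[
\Theta(jj')=\iota(j)\,\Theta(j').
\]
Thus $\iota\colon\cJ_\C\to\C W$ is an isomorphism of algebras, and $\iota(1_\cF)=e_\cF$ for all $\cF$. By the claim, $j_y=\iota^{-1}(\mathcal D_y(0))$ satisfies $j_yt_w=\lambda_w(y)t_w$ for all $w$. If $w$ lies in the right cell of $z$, then $t_w=t_zt_w$, and so $\lambda_w=\lambda_z$. The lines indexed by this cell span the right ideal $\iota(t_z)\C W$, which affords the character of the cell.

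It remains to show that $\lambda_z=\lambda_{z'}$ implies $z=z'$. By \ref{cellfacts}(ii) and Theorem \ref{thmB}, such $z$ and $z'$ belong to the same family. Let $\chi$ be its special character. By (iii), some homogeneous vector of $e\Delta(\chi)$ has non-zero image in $L(\chi)$. It generates $\Delta(\chi)$, because $L(\chi)$ is the only simple graded quotient. By (i), $e\Delta(\chi)$ is then a cyclic $Z$-module.

Its fibre at the orbit of $v_0$ is $\chi$, which is therefore cyclic for the commuting symmetric operators $\mathcal D_y(0)$. So their joint eigenspaces on $\chi$ are lines. The orthogonal idempotents $\iota(t_z)$ and $\iota(t_{z'})$ are both non-zero on $\chi$, and their images are eigenspaces for $\lambda_z$ and $\lambda_{z'}$. Hence $z=z'$.
\end{proof}

\section{Conclusions}

\begin{paran}
For every $W$ and every $k$, the Calogero--Moser partition now lies between two explicitly known partitions. It is coarser than the partition into Rouquier families by Theorem \ref{thmA}. It is finer than the partition into the Euler families of \cite{Thi}, which is given by the eigenvalues of $A$. It is therefore determined wherever these two agree, and for all Coxeter groups. We have not determined it completely for the non-real groups $G_{16},\dots,G_{19}$, $G_{21}$, $G_{29}$ and $G_{31},\dots,G_{34}$.

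Proposition \ref{key} suggests why equality can fail. The idempotent of a Rouquier family only has to be integral, whereas that of a Calogero--Moser family is diagonal in a distinguished integral basis.
\end{paran}

\begin{question}
The following problems remain.
\begin{itemize}
\item[(a)] For Coxeter groups, the frame of \ref{coxframe} consists of Kazhdan--Lusztig bases. Do the adapted frames of a non-real group admit an algebraic description?
\item[(b)] Do Calogero--Moser and Rouquier families coincide for all groups whose reflections have order two?
\item[(c)] Does Theorem \ref{thmC} hold for unequal parameters? Our separation of the cells uses special characters and does not extend.
\end{itemize}
\end{question}

\end{document}
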